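\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[top=3cm, bottom=3.5cm, left=2.5cm, right=2.5cm]{geometry}

\def\Z{{\mathbb{Z}}}
\def\P{{\mathbb{P}}}
\def\cB{{\mathcal{B}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Gibbs states of non-planar Potts models in two dimensions and uniqueness of crossing clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the ferromagnetic $q$-state Potts model on doubly periodic graphs which need not be planar.
We show that every Gibbs state is a mixture of the $q$ ordered states, provided that in the random-cluster representation
large annuli have a unique crossing cluster and the influence of the boundary at distance $n$ is $O(1/n)$.
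For every $q$, we verify both conditions for slabs and for finite range interactions on $\Z^2$ that are invariant under the rotation by $\pi/2$,
at all subcritical temperatures outside a closed set of measure zero.
For these models and temperatures this answers a question of Coquille, Duminil-Copin, Ioffe and Velenik.
An example on a slab with two layers shows that exceptional temperatures do occur.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a connected locally finite graph on which $\Z^2$ acts freely by automorphisms $x\mapsto x+z$, with finitely many orbits.
Let $J_e>0$, $e\in E$, be coupling constants invariant under this action.
Fix a set $V_0$ of representatives of the orbits, and write $\pi(x)=z$ if $x$ lies in the \emph{cell} $V_0+z$.
We call $G$ \emph{symmetric} if some automorphism preserving $J$ maps each cell $V_0+z$ onto $V_0+z^\perp$, where $(z_1,z_2)^\perp=(-z_2,z_1)$.
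The main examples are the slabs $\Z^2\times\{0,\ldots,k\}^{d-2}$, and $\Z^2$ with a finite range interaction $J_{xy}=J(x-y)\geq0$ such that $J(z^\perp)=J(z)$
and the support of $J$ generates $\Z^2$.

\smallskip

Let $q\geq2$ be an integer and $\beta>0$. For finite $\Lambda\subset V$ and $\tau\in\{1,\ldots,q\}^V$, the Potts measure $\mu^\tau_\Lambda$ gives to each colouring $\sigma$
that agrees with $\tau$ outside $\Lambda$ a probability proportional to
\[
\exp\Big(\beta\sum_{e=xy:\ e\cap\Lambda\neq\emptyset}J_e\,\mathbf 1_{\sigma_x=\sigma_y}\Big).
\]
A \emph{Gibbs state} is a probability measure on colourings of $V$ with these conditional distributions.
The constant boundary conditions give, as $\Lambda\uparrow V$, translation invariant Gibbs states $\mu^1,\ldots,\mu^q$.
There is $\beta_c\in(0,\infty)$ such that they are distinct for $\beta>\beta_c$, while for $\beta<\beta_c$ there is only one Gibbs state.

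\medskip

The question addressed in this paper is whether
\begin{equation}\label{eq:AH}
\text{every Gibbs state is a convex combination of }\mu^1,\ldots,\mu^q.
\end{equation}
On $\Z^3$ the answer is negative, because interfaces can be rigid \cite{Dob}.
For the nearest neighbour Ising model on $\Z^2$, \eqref{eq:AH} is the theorem of Aizenman \cite{Aiz} and Higuchi \cite{Hig}; see also \cite{GH,CV}.
Coquille, Duminil-Copin, Ioffe and Velenik \cite{CDIV} proved it for the nearest neighbour Potts model on $\Z^2$ with $\beta>\beta_c$,
and Glazman and Manolescu \cite{GM} gave another approach, which also describes the Gibbs states at $\beta_c$.
All these proofs use planarity: interfaces are curves, and they cut the system into pieces with pure boundary conditions.
For non-planar models, Dobrushin and Shlosman \cite{DS} treated very low temperatures.
At general temperatures, Bodineau \cite{Bod06} and Raoufi \cite{Rao} classified the Gibbs states of the Ising model that are already known to be translation invariant.
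The extension of \eqref{eq:AH} to finite range Potts models is posed as an open problem in \cite[Section~1.3]{CDIV}.
Two obstacles are named there: one has to define interfaces away from the perturbative regime, and one has to control relaxation from impure boundary conditions.

A similar lack of planarity arises in Kesten's construction \cite{Kes} of the incipient infinite cluster.
Basu and Sapozhnikov \cite{BS} overcame it by observing that an explored annulus with a \emph{unique crossing cluster} separates the inside from the outside as well as an open circuit does.
We use this idea to deal with both obstacles.

\medskip

Our first result derives \eqref{eq:AH} from two assumptions on the random-cluster model, (A1) uniqueness of crossing clusters and (A2) a mild bound on the influence of the boundary.
Our second result, Theorem~\ref{thm:sym}, is unconditional:
\emph{for every symmetric $G$ and every $q$, \eqref{eq:AH} holds for all $\beta$ outside a closed set of Lebesgue measure zero.}
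This falls short of a statement for every $\beta>\beta_c$, but in this generality such a statement is false, see Theorem~\ref{thm:ex}.
Our main concern is $q\geq3$, where the correlation inequalities of the Ising model are not available.

We need some notation. Let $|\cdot|$ be the supremum norm on $\Z^2$. All distances in $G$ are measured between projections. Put
\[
B(z,n)=\{y\in\Z^2:|y-z|\leq n\},\quad Q(z,n)=\pi^{-1}B(z,n),\quad \partial Q(z,n)=Q(z,n)\setminus Q(z,n-1),
\]
and omit $z$ if $z=0$. We may replace $\Z^2$ by $(2N+1)\Z^2$ and $V_0$ by $Q(N)$, which preserves symmetry. Taking $N$ large, we assume from now on that
the end-vertices of each edge are at distance at most $1$, and that $Q(z,1)$ is contained in one connected component $W_z$ of $Q(z,2)$.
The set $W(A)=\bigcup_{z\in A}W_z$ is then connected whenever $A\subset\Z^2$ is. We write $E(X)$ for the set of edges with both end-vertices in $X$.

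For finite $X\subset V$ and a partition $\xi$ of its boundary vertices, the random-cluster measure $\phi^\xi_X$ gives to $\omega\in\{0,1\}^{E(X)}$ a probability proportional to
$q^{k^\xi(\omega)}\prod_e(e^{\beta J_e}-1)^{\omega_e}$. Here $k^\xi(\omega)$ counts open clusters after each class of $\xi$ has been identified to a point.
The superscripts $0$ and $1$ denote the free and the wired boundary conditions.
We use without comment the FKG inequality, monotonicity in $\beta$, $\xi$ and $X$, the domain Markov and finite energy properties, and the Edwards--Sokal coupling; see \cite{Gri}.

Say that $z\in\Z^2$ is \emph{$n$-good} if exactly one open cluster of $Q(z,10n)$ meets both $Q(z,2n)$ and $\partial Q(z,4n)$, and this cluster connects $Q(z,n)$ to $\partial Q(z,10n)$.
We call it the \emph{main cluster} of $z$. Define
\[
b(n)=\max_\xi\phi^\xi_{Q(20n)}[0\text{ is not $n$-good}],\qquad
\Delta(n)=\max_{e:\ e\cap V_0\neq\emptyset}\big(\phi^1_{Q(n)}[\omega_e]-\phi^0_{Q(n)}[\omega_e]\big),
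\]
with $b(n)=\Delta(n)=1$ for $n\leq0$. The function $\Delta$ is non-increasing.

\begin{itemize}
\item[{\bf (A1)}] (Uniqueness of crossing clusters) For every $k$, $n^kb(n)\to0$ as $n\to\infty$.
\item[{\bf (A2)}] (Influence of the boundary) $\liminf_{n\to\infty}n\Delta(n)<\infty$.
\end{itemize}

\begin{theorem}\label{thm:main}
If (A1) and (A2) hold at $\beta$, then the extremal Gibbs states at $\beta$ are exactly $\mu^1,\ldots,\mu^q$.
In particular, \eqref{eq:AH} holds and every Gibbs state is translation invariant.
\end{theorem}

\paragraph{Comments on (A1):}
\begin{enumerate}
\item
Estimates of this kind underlie Pisztora's coarse graining \cite{Pis}. For $q=2$ on $\Z^d$, $d\geq3$, they hold in the whole supercritical phase \cite{Bod05,Sev}.
See \cite{GKPPS} for real-valued spin models and \cite{DERST} for supercritical sharpness of Bernoulli percolation on transitive graphs.
\item
In Section~\ref{sec:sym} we prove (A1) for symmetric $G$, all $q$ and all $\beta>\beta_c$. This is the only place where symmetry is used.
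The subcritical counterpart on slabs is due to Manolescu and Raoufi \cite{MR}.
\end{enumerate}

\paragraph{Comments on (A2):}
\begin{enumerate}
\setcounter{enumi}{2}
\item
On every $G$, (A2) holds for almost every $\beta$. Indeed, let $Z^1$ and $Z^0$ be the wired and free partition functions in $Q(n)$. Then $q^{-Cn}\leq Z^1/Z^0\leq1$, and
\[
\frac{d}{d\beta}\log\frac{Z^1}{Z^0}=\sum_{e\in E(Q(n))}\frac{J_e}{1-e^{-\beta J_e}}\big(\phi^1_{Q(n)}[\omega_e]-\phi^0_{Q(n)}[\omega_e]\big)\geq cn^2\Delta(2n),
\]
since $Q(n)\subset Q(z,2n)$ for $z\in B(n)$. Consequently,
\begin{equation}\label{eq:int}
\int_0^\infty\Delta(n)\,d\beta\leq \frac Cn,
\end{equation}
and Fatou's lemma applies.
\item
Finite size criteria for mixing, such as those in \cite{MO}, require the influence multiplied by the size of the boundary to be small.
In Lemma~\ref{l:mix} we show that under (A1) it is enough that this product is bounded, which is all that \eqref{eq:int} provides.
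\end{enumerate}

Let us outline the proof of Theorem~\ref{thm:main}. Prescribe the colours in a box of size $n$ and outside a box of size $5n$.
We show that translating the inner colouring changes its probability by at most a constant factor; see \eqref{eq:shift}.
The interface is defined as the set of bad blocks attached to the boundary of the annulus, and it is found by an exploration.
Uniqueness of crossing clusters implies that the explored edges alone keep different colours apart; see Lemma~\ref{l:colour}.
The interface has size $O(n)$, so many concentric squares cut it in boundedly many places. We translate the part inside such a square and repair these places.
This costs a bounded factor, by the quasi-multiplicativity estimate of Lemma~\ref{l:qm}, which again rests on uniqueness of crossing clusters.
Surgery of interfaces goes back to \cite{DS}, a reduction to boundedly many crossings is used in \cite{CDIV},
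and the passage from a bounded cost of translation to invariance is in the spirit of \cite{BLP}.

Constants $c,C\in(0,\infty)$ may depend on $G$, $J$, $q$, $\beta$, and may change from line to line.

\section{Proof of Theorem~\ref{thm:main}}

We begin with two remarks on good boxes. First,
\begin{equation}\label{eq:chain}
\begin{array}{c}
\text{if $z$ is $n$-good, $z'$ is $n'$-good, $n\leq n'\leq2n$ and $|z-z'|\leq n$,}\\
\text{then their main clusters intersect.}
\end{array}
\end{equation}
Indeed, the main cluster of $z$ contains a path that starts in $Q(z',2n')$ and leaves $Q(z',4n')$.

Second, let $L$ be a large integer. We refer to the points of $L\Z^2$ as \emph{sites}, and call a site \emph{good} if it is $L$-good and \emph{bad} otherwise.
Each site has four neighbours and eight $*$-neighbours. If $A$ is a set of sites, then for any random-cluster measure whose domain contains the boxes $Q(z,20L)$, $z\in A$,
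\begin{equation}\label{eq:peierls}
\text{the probability that all sites of $A$ are bad is at most }b(L)^{|A|/41^2}.
\end{equation}
We fix $L$ such that $b(L)$ is below an absolute constant, small enough for the Peierls arguments below.

\smallskip

The main step is the following estimate. Put $X_n=W(B(n))$ and $\Lambda_n=V\setminus W(\{z:|z|\geq5n\})$.
For a colouring $a$ of $X_n$, let $a+\theta$ be its translate to $X_n+\theta$.

\begin{proposition}\label{p:shift}
There is $C$ such that for all large $n\in L\Z$, all $\tau$, all colourings $a$ of $X_n$, and $\theta\in\{(L,0),(0,L)\}$,
\begin{equation}\label{eq:shift}
\mu^\tau_{\Lambda_n}[\sigma=a\text{ on }X_n]\leq C\,\mu^\tau_{\Lambda_n}[\sigma=a+\theta\text{ on }X_n+\theta].
\end{equation}
\end{proposition}

We first prove two lemmas on mixing, then the proposition, and then deduce the theorem.

\begin{lemma}\label{l:mix}
For all $\alpha,\varepsilon>0$ there is $n_0$ such that
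\begin{equation}\label{eq:contract}
n\geq n_0\ \text{ and }\ n\Delta(n)\leq\alpha\quad\Longrightarrow\quad\Delta(4n)\leq3\varepsilon\,\Delta(n).
\end{equation}
The number $n_0$ depends on $\beta$ only through $L$. Consequently, $n^k\Delta(n)\to0$ for every $k$.
\end{lemma}

\begin{proof}
Let us derive the last claim from \eqref{eq:contract}. By (A2) and \eqref{eq:contract} with $\varepsilon=\frac1{12}$, there are $\alpha$ and $n$ with $4^jn\,\Delta(4^jn)\leq\alpha$ for all $j\geq0$.
Then, for any $\varepsilon$, \eqref{eq:contract} applies to $4^jn$ for all large $j$, and the claim follows.

We prove \eqref{eq:contract} by a disagreement coupling, in the manner of \cite{BM,Ale}.
We construct $\omega\leq\omega'$ with laws $\phi^0_{Q(4n)}$ and $\phi^1_{Q(4n)}$ by revealing sets of edges one after another.
Each set is chosen according to what has been seen so far, and is sampled from a monotone coupling of the two conditional laws.
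The revealed configurations induce boundary conditions $\xi\leq\xi'$ on the unrevealed edges. Let the \emph{defect} be the number of classes of $\xi$ minus that of $\xi'$.
If the defect is at most $K$, the two conditional laws have density at least $q^{-K}$ with respect to each other.
Once the defect is $0$, we sample the two configurations identically, so that it remains $0$.

Let $\Gamma$ be a nearest neighbour circuit of sites around the origin, all good in $\omega$, and put $M(\Gamma)=\bigcup_{z\in\Gamma}E(Q(z,10L))$.
Every other edge is at distance at least $10L$ from $\Gamma$, and lies either inside or outside $\Gamma$.
An open path in $M(\Gamma)$ that joins an inside edge to an outside edge passes within distance $L$ of some $z\in\Gamma$, and hence meets the main cluster of $z$.
By \eqref{eq:chain}, all such paths belong to one cluster of $M(\Gamma)$. Thus no connection between inside edges depends on the configuration outside. We conclude:
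\begin{equation}\label{eq:defect}
\begin{array}{c}
\text{if all unrevealed edges are inside $\Gamma$, and $\omega,\omega'$ differ on at most $K$ revealed edges}\\
\text{in $M(\Gamma)$ or inside $\Gamma$, then the defect is at most $K$.}
\end{array}
\end{equation}

Let $K$ and $k$ be constants to be chosen, and $m=\lfloor n/(2k)\rfloor$. We reveal the edges not in $E(Q(2n))$ and then perform $k$ stages.
A stage starts with unrevealed set $E(Q(r))$ and ends with unrevealed set $E(Q(r-2m))$. It has two parts.

In the first part we look, among the sites with $r-m+20L\leq|z|\leq r-20L$, for the outermost $\omega$-good circuit $\Gamma_1$, then for the outermost one $\Gamma_2$ strictly inside $\Gamma_1$, and so on.
Exploring from the outside, we find $\Gamma_j$ without revealing any inside edge, and we then reveal all remaining outside edges.
We stop, and declare the search successful, when $\omega$ and $\omega'$ differ on at most $K$ edges of $M(\Gamma_j)$.
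By \eqref{eq:peierls}, with probability $1-o(1)$ as $n\to\infty$, at least half of the sites of every self-avoiding $*$-path across this annulus are good,
and then there are at least $cm$ circuits $\Gamma_j$.
Each edge belongs to at most $21^2$ of the sets $M(\Gamma_j)$, and the expected number of disagreements in the annulus is at most $Cmn\Delta(n)\leq C\alpha m$.
So we can choose $K$, independently of $k$, such that for large $n$ the search fails with probability at most $\varepsilon$.

In the second part we reveal at once all the remaining edges that are not in $E(Q(r-2m))$. We use a monotone coupling which maximizes the probability of agreement.
It exists because two stochastically ordered laws remain ordered after their minimum is subtracted from both.
After a successful search, the two samples agree with probability at least $q^{-K}$, by \eqref{eq:defect}.
If they agree and $\omega$ has a good circuit with $r-2m+20L\leq|z|\leq r-m-20L$, then the defect is $0$ at the end of the stage, again by \eqref{eq:defect}.

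The probability $p_i$ that the defect is positive after $i$ stages therefore satisfies
\[
p_i\leq p_{i-1}-q^{-K}(p_{i-1}-\varepsilon)+o(1).
\]
Choose $k$ with $(1-q^{-K})^k\leq\varepsilon$. Then $p_k\leq3\varepsilon$ for large $n$.
The edges of $Q(n)$ are still unrevealed after $k$ stages, so $\Delta(4n)\leq p_k\Delta(n)$.
\end{proof}

In particular, the free and wired measures have the same infinite volume limit, which we denote by $\phi$.
If $u$ is a configuration on finitely many edges, we also write $u$ for the event that $\omega$ coincides with it there.
The next lemma is a version of Alexander's ratio weak mixing \cite{Ale} which allows the two sets of edges to come close to each other.

\begin{lemma}\label{l:qm}
Let $r\geq1$, let $I\subset E(Q(r-1))$, and let $O$ be a finite set of edges with no end-vertex in $Q(r)$. Let $d(z)$ be the distance from $z$ to $I\cup O$.
For all configurations $u$ on $I$ and $v$ on $O$,
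\[
\Big|\log\frac{\phi[u,v]}{\phi[u]\,\phi[v]}\Big|\leq C\Big(1+\sum_{|z|=r}d(z)^{-5}\Big).
\]
\end{lemma}

\begin{proof}
Put $n(z)=\lfloor d(z)/20\rfloor$ and $M=\bigcup_{|z|=r}E(Q(z,10n(z)))$. This set is disjoint from $I\cup O$.
For a configuration $m$ on $M$ and an event $A$ determined by $I\cup O$, let $f_A(m)=\log(\phi[m|A]/\phi[m])$. By Bayes' formula, for every $m$,
\begin{equation}\label{eq:bayes}
\log\frac{\phi[u,v]}{\phi[u]\,\phi[v]}=\log\frac{\phi[u,v|m]}{\phi[u|m]\,\phi[v|m]}+f_u(m)+f_v(m)-f_{u,v}(m).
\end{equation}
We average this identity over $m$ with respect to $\phi$.

Call the edges of $E(Q(r))\setminus M$ inner, and the other edges not in $M$ outer.
Let $N(m)$ be the number of clusters of $m$, single vertices included, that touch both an inner and an outer edge.
In a large box with free boundary conditions, and given $m$, the number of clusters is a function of the inner edges, plus a function of the outer edges, plus a term between $0$ and $N(m)$.
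Hence the first term on the right of \eqref{eq:bayes} is at most $CN(m)$ in absolute value.

A cluster counted by $N(m)$ meets some cell $z$ with $|z|=r$ and reaches distance $10n(z)$ from it. If $n(z)\geq1$ and $z$ is $n(z)$-good, it contains the main cluster of $z$.
The values of $n(\cdot)$ at adjacent points differ by at most $1$, so by \eqref{eq:chain} each arc of such points $z$ accounts for at most one cluster.
Any other point accounts for at most $|V_0|$ clusters. Therefore
\[
\phi[N]\leq1+C\sum_{|z|=r}b(n(z)).
\]

By Jensen's inequality, $\phi[f_A]\leq0\leq\phi[f_A|A]$. By finite energy, changing one edge of $m$ changes $f_A$ by at most $C$.
Both $\phi$ and $\phi[\,\cdot\,|A]$ lie stochastically between $\phi[\,\cdot\,|I\cup O\text{ closed}]$ and $\phi[\,\cdot\,|I\cup O\text{ open}]$. Coupling both monotonically with the latter, we get
\[
|\phi[f_A]|\leq C\sum_{e\in M}\big(\phi[\omega_e|I\cup O\text{ open}]-\phi[\omega_e|I\cup O\text{ closed}]\big)\leq C\sum_{|z|=r}d(z)^2\Delta(\lfloor d(z)/2\rfloor-1).
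\]
It remains to apply (A1) and Lemma~\ref{l:mix}.
\end{proof}

\medskip

We turn to Proposition~\ref{p:shift}. Call the vertices of $X_n\cup(V\setminus\Lambda_n)$ \emph{frozen}, and colour them by $a$ and $\tau$.
Let $F$ be the set of edges with a non-frozen end-vertex, and $D$ the event that no open path in $F$ joins frozen vertices of different colours. Put
\[
Y=E(X_n)\cup E\big(W(\{z:5n\leq|z|\leq6n\})\big).
\]
Define $F'$, $D'$, $Y'$ in the same way, with $X_n+\theta$ and $a+\theta$ in place of $X_n$ and $a$.

By the Edwards--Sokal expansion, the left side of \eqref{eq:shift} is proportional to the Boltzmann weight of $a$ on $E(X_n)$ times
\begin{equation}\label{eq:ES}
\sum_{\omega\in\{0,1\}^F}\mathbf 1_D(\omega)\,q^{k(\omega)}\prod_{e\in F}(e^{\beta J_e}-1)^{\omega_e},
\end{equation}
where $k(\omega)$ counts the clusters without frozen vertices.
Opening $Y$ wires each of the two boundaries of $F$, so that the total number of clusters is $k(\omega)+1$ or $k(\omega)+2$.
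Thus \eqref{eq:ES} is, within a factor $q$, proportional to $\phi[Y\text{ open},D]$.
The Boltzmann weight and the constants of proportionality are the same for the translated colouring. It is therefore enough to prove that
\begin{equation}\label{eq:shiftFK}
\phi[Y\text{ open},D]\leq C\,\phi[Y'\text{ open},D'].
\end{equation}

\paragraph{The interface.}
Let $\mathcal A$ be the set of sites with $n+30L\leq|z|\leq5n-30L$.
Let $\cB_0$ consist of the sites not in $\mathcal A$ and the sites of the horizontal axis; this set is connected.
Let $\cB$ be the union of $\cB_0$ and all the $*$-clusters of bad sites of $\mathcal A\setminus\cB_0$ that are $*$-adjacent to it. Put
\[
T=\cB\cap\mathcal A,\qquad U=F\cap\bigcup_{z\in\cB}E(Q(z,20L)).
\]
The set $\cB$ can be found by an exploration that queries exactly the edges of $U$.
Namely, for each site $z$ known to be in $\cB$ we query, in a fixed order, the new edges of $F$ in $Q(z,20L)$. They determine which $*$-neighbours of $z$ are in $\cB$.
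By an \emph{outcome} we mean the set $U$ together with the configuration on it. Distinct outcomes are disjoint events.

There are at most $e^{Cn}C_0^k$ possible sets $\cB\setminus\cB_0$ of size $k$, where $C_0$ is an absolute constant.
So \eqref{eq:peierls} gives $\phi[|T|\geq k\,|\,Y\text{ open}]\leq e^{Cn-k}$.
On the other hand $\phi[D|Y\text{ open}]\geq e^{-Cn}$, since $D$ occurs if all edges of $F$ at frozen vertices are closed. Hence
\begin{equation}\label{eq:size}
\phi\big[\,|T|\ \big|\ Y\text{ open},D\big]\leq Cn.
\end{equation}

\begin{lemma}\label{l:colour}
Let $\omega\in D$. There is a colouring $s$ of $V$, which depends only on the outcome and agrees with the colours of the frozen vertices,
such that every edge of $F$ with end-vertices of different colours belongs to $U$ and is closed. In particular, $D$ is a union of outcomes.
\end{lemma}

\begin{proof}
Let $\bar\omega$ be obtained from $\omega$ by opening $F\setminus U$. It suffices to show that $\bar\omega\in D$,
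since we can then give each cluster of $\bar\omega$ the colour of its frozen vertices, or colour $1$ if it has none.

Call a nearest neighbour component of $L\Z^2\setminus\cB$ a hole, and call the set of its sites that are $*$-adjacent to $\cB$ its rim. All sites of a rim are good.
Since $\cB$ is $*$-connected, each rim is $*$-connected (see, e.g., \cite{Tim}). By \eqref{eq:chain}, the main clusters along a rim are connected to each other by $\omega$-open edges of $F$.

For a vertex $x$, let $[x]$ be a site nearest to $\pi(x)$. Call $x$ deep if $[x]$ is neither in $\cB$ nor $*$-adjacent to it.
Edges of $F\setminus U$ are at distance at least $20L$ from $\cB$, so their end-vertices are deep. Frozen vertices are not deep.
Take an $\bar\omega$-open path in $F$ between frozen vertices. Each of its edges outside $U$ lies in a segment $x_0,\ldots,x_l$ in which all vertices except $x_0$ and $x_l$ are deep.
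The sites $[x_0]$ and $[x_l]$ belong to the rim of the same hole.
The segment is $\omega$-open up to its first edge outside $U$, and by then it has left $Q([x_0],4L)$. So $x_0$ is in the main cluster of $[x_0]$, and likewise $x_l$ is in the main cluster of $[x_l]$.
Thus each such segment can be replaced by an $\omega$-open path in $F$. Since $\omega\in D$, the two frozen vertices have the same colour.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:shift}]
Let $u$ be an outcome contained in $D$, extended by declaring $Y$ open. Call an integer $r\in[2n,3n]$ \emph{thin} for $u$ if
\[
\sum_{z\in T}\big(1+\big||z|-r\big|\big)^{-2}\leq K.
\]
The sum of the left side over $r$ is at most $3|T|$. By \eqref{eq:size} and Markov's inequality we can fix $K$ such that, with conditional probability at least $\frac12$, at least $\frac n2$ radii are thin. That is,
\begin{equation}\label{eq:thin}
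\frac n4\,\phi[Y\text{ open},D]\leq\sum_{r=2n}^{3n}\ \sum_{u:\ r\text{ thin}}\phi[u].
\end{equation}

Fix $u$ and a thin $r$, and let $\mathcal C=\{z\in\Z^2:|z|=r\}$. At most $C$ edges of $U$ are within distance $5L$ of $\mathcal C$.
Let $I$ be the set of edges of $U\cup Y$ contained in $Q(r-2L)$, and $O$ the set of those with no end-vertex in $Q(r)$. Let $u_I$ and $u_O$ be the restrictions of $u$.

The sets $I$, $I+\theta$ and $O$ lie within distance $22L$ of $\cB$. For $1\leq j\leq n/2$, thinness implies that at most $Cj^2$ sites of $\cB$ are within distance $j+22L$ of $\mathcal C$.
So at most $Cj^3$ points of $\mathcal C$ are within distance $j$ of $I\cup(I+\theta)\cup O$, and for larger $j$ this bound is trivial.
The sum in Lemma~\ref{l:qm} is thus bounded for both pairs $(I,O)$ and $(I+\theta,O)$. By translation invariance of $\phi$,
\begin{equation}\label{eq:cost}
\phi[u]\leq\phi[u_I,u_O]\leq C\,\phi[u_I]\,\phi[u_O]\leq C\,\phi[u_I+\theta,u_O].
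\end{equation}

Next we repair the configuration along $\mathcal C$. Take $s$ from Lemma~\ref{l:colour}, and put $s'(x)=s(x-\theta)$ for $x\in Q(r)$ and $s'(x)=s(x)$ otherwise.
This colouring extends $a+\theta$ and $\tau$. Consider an edge $e=xy\in F'$ with $s'(x)\neq s'(y)$.
\begin{itemize}\itemsep0pt
\item[(a)] If $x,y\notin Q(r)$, then $e\in O$ and $e$ is closed in $u_O$.
\item[(b)] If $x,y\in Q(r)$, then $e-\theta$ is a closed edge of $U$. Either $e-\theta\in I$, and $e$ is closed in $u_I+\theta$, or $e-\theta$ is within distance $5L$ of $\mathcal C$.
\item[(c)] If $x\in Q(r)$ and $y\notin Q(r)$, then $s(x-\theta)\neq s(y)$. These two vertices are joined by a path within distance $2L$ of $x$, and this path contains an edge of $U$.
\end{itemize}
So the set $P$ of such edges that are not in $(I+\theta)\cup O$ has at most $C$ elements. The event
\[
\mathcal E(u,r)=\{u_I+\theta,\ u_O,\ P\text{ closed}\}
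\]
is contained in $\{Y'\text{ open}\}\cap D'$, because on it $s'$ is constant along open paths in $F'$. By \eqref{eq:cost} and finite energy, $\phi[u]\leq C\,\phi[\mathcal E(u,r)]$.

Finally, for fixed $r$, a configuration $\omega'$ belongs to at most $C$ of the events $\mathcal E(u,r)$. Indeed, $u$ can be recovered by running the exploration again.
A query of an edge $e$ contained in $Q(r-2L)$ is answered by $\omega'_{e+\theta}$, and a query of an edge $e$ with no end-vertex in $Q(r)$ is answered by $\omega'_e$.
There are at most $C$ other queries. So $u$ is determined by $\omega'$ and a binary string of bounded length.

Each inner sum in \eqref{eq:thin} is therefore at most $C\,\phi[Y'\text{ open},D']$, which proves \eqref{eq:shiftFK}.
\end{proof}

\paragraph{End of the proof of Theorem~\ref{thm:main}.}
Every Gibbs state is a mixture of extremal ones, and extremal states are tail trivial \cite[Chapter~7]{Geo}. Let $\mu$ be extremal and $\mu'=\mu[\,\cdot+\theta]$.
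Averaging \eqref{eq:shift} over $\tau$ and letting $n\to\infty$, we get $\mu\leq C\mu'$, with $C>1$.
Then $\mu'$ is a convex combination of the Gibbs states $\mu$ and $(C\mu'-\mu)/(C-1)$. Since $\mu'$ is extremal, $\mu'=\mu$. Thus $\mu$ is invariant under $L\Z^2$.

Sample $\sigma$ from $\mu$, and obtain $\omega$ by opening each monochromatic edge $e$ independently with probability $1-e^{-\beta J_e}$.
The joint law $\P$ is invariant and mixing under $L\Z^2$. We claim that $\omega$ has law $\phi$.
Given the colours of the frozen vertices, the law of $\omega$ on $F$ is proportional to the summand in \eqref{eq:ES}. So the expectation of $|T|$ is at most $Cn$, by \eqref{eq:size}.
Given also the outcome, the law on $F\setminus U$ is a random-cluster measure, by Lemma~\ref{l:colour}.
Let $A$ be an event determined by $E(Q(j))$, let $k>j$, and let $n$ be large. If a site $z$ with $2n\leq|z|\leq3n$ is at distance more than $k+20L$ from $T$,
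then the conditional probability of $A+z$ differs from $\phi[A]$ by at most $Cj^2\Delta(k-j)$. Averaging over all sites $z$ with $2n\leq|z|\leq3n$,
\[
|\P[A]-\phi[A]|\leq Cj^2\Delta(k-j)+Ck^2/n.
\]
The claim follows by letting $n\to\infty$ and then $k\to\infty$.

By (A1), the origin is $\phi$-almost surely $n$-good for all large $n$. So, by \eqref{eq:chain}, there is exactly one infinite cluster.
By ergodicity its colour is a constant $i$. Given $\omega$, the finite clusters have independent uniform colours, as in any Edwards--Sokal coupling.
This is the description of $\mu^i$, so $\mu=\mu^i$. By the symmetry between colours, each of $\mu^1,\ldots,\mu^q$ is extremal.
\qed

\section{Uniqueness of crossing clusters for symmetric graphs}\label{sec:sym}

This section establishes (A1) in the whole supercritical phase of a symmetric graph, which yields our second result.

\begin{theorem}\label{thm:sym}
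Let $G$ be symmetric and $q\geq2$. There is a closed set $\mathcal N\subset[\beta_c,\infty)$ of Lebesgue measure zero such that \eqref{eq:AH} holds for all $\beta\notin\mathcal N$.
\end{theorem}

The main work is to prove long range order under free boundary conditions.

\begin{lemma}\label{l:lro}
Let $G$ be symmetric and $\beta>\beta_c$. There are $c>0$ and $w_0$ such that for all $w\geq w_0$, all rectangles $R\subset\Z^2$ with side lengths in $[w,w^3]$, and all $x,y\in W(R)$,
\[
\phi^0_{W(R)}[x\leftrightarrow y]\geq c.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
Fix $\beta'>\beta_c$. We first show, by a standard argument with successive layers (cf.\ \cite{Pis}), that uniformly in $\beta\geq\beta'$,
\begin{equation}\label{eq:A1}
b(n)\leq Ce^{-c\sqrt n}.
\end{equation}
By monotonicity, the constants in Lemma~\ref{l:lro} are uniform in $\beta\geq\beta'$. Let $w=\lfloor\sqrt n\rfloor$.
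There are $c\sqrt n$ rectangles of length $11n$ and height $w$ in $[0,11n]\times[0,n]$ at mutual distance at least $5$.
In each of them the two ends are connected with conditional probability at least $c$. So $Q(n)$ is connected to $\partial Q(10n)$ except with probability $e^{-c\sqrt n}$.

Now fix $x,y\in Q(2n)$. Let $r_j=2n+j(w+10)$ for $1\leq j\leq\sqrt n$, and $O_j=W(\{z:|z|\geq r_j\})$. At step $j$ reveal the edges with no end-vertex in $O_j$.
Suppose that the revealed clusters of $x$ and $y$ are distinct and both adjacent to $O_j$. This is so for every $j$ if $x$ and $y$ are connected to $\partial Q(4n)$ but not to each other in $Q(10n)$.
Choose edges from the two clusters to vertices $x',y'\in O_j$. These vertices lie in $W(\{z:r_j\leq|z|\leq r_j+w\})$.
This annulus is a union of four overlapping rectangles. By Lemma~\ref{l:lro} and the FKG inequality, with conditional probability at least $c$
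the two edges are open and $x'\leftrightarrow y'$ in the annulus. Then the clusters have merged at step $j+1$. A union bound over $x,y$ gives \eqref{eq:A1}.

Let $\mathcal N$ consist of $\beta_c$ and all $\beta>\beta_c$ at which (A2) fails. It has measure zero by \eqref{eq:int}, and \eqref{eq:AH} holds outside it by Theorem~\ref{thm:main}.
To see that it is closed, let $\beta>\beta'$, $\beta\notin\mathcal N$. By \eqref{eq:A1}, the number $n_0$ in Lemma~\ref{l:mix} for $\alpha=1$ and $\varepsilon=\frac1{12}$ can be chosen uniformly on $[\beta',\infty)$.
By the same lemma, $n\Delta(n)<1$ at $\beta$ for some $n\geq n_0$. By continuity this holds in a neighbourhood of $\beta$, where iterating \eqref{eq:contract} gives (A2).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:lro}]
Fix $\beta_*\in(\beta_c,\beta)$ and put $\delta=(\beta-\beta_*)/11$. Let $\phi_t$ be the wired infinite volume measure at inverse temperature $t\in[\beta_*,\beta]$.
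It is invariant under translations and the rotation, and it has almost surely exactly one infinite cluster, by the Burton--Keane argument \cite[Chapter~5]{Gri}.

We use four facts about sprinkling. Let $\beta_*\leq t<t+h\leq\beta$, let $\rho=ch$ with $c$ small, and let $\zeta$ be an independent Bernoulli percolation with parameter $\rho$.
Let $H$ be the maximal number of edge-disjoint open paths between two given disjoint sets, within a given finite set.
The first three facts hold for $\phi_t$ and also in any finite domain with a fixed boundary condition. They are standard, see \cite{GP} and \cite[Chapters~2 and~3]{Gri}.
\begin{itemize}\itemsep0pt
\item[(S1)] If $\omega$ has law $\phi_t$, then $\omega\cup\zeta$ is dominated by $\phi_{t+h}$.
\item[(S2)] $\phi_{t+h}[H<k]\leq\rho^{-k}\phi_t[H=0]$.
\item[(S3)] $\phi_{t+h}[H=0]\leq\exp(-\rho\,\phi_t[H])$.
\item[(S4)] Suppose that each of $k$ edge-disjoint paths comes within distance $1$ of a path $\gamma$. Except with probability $\exp(-c\rho^Ck)$, there is $z\in\pi(\gamma)$ such that
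$W_z$ meets one of the $k$ paths and all edges of $W_z$ are open in $\zeta$.
\end{itemize}
We recall the reasons. The probability that an edge is open given all the others increases by at least $\rho$ from $t$ to $t+h$.
Coupling the heat-bath dynamics gives (S1), and shows that $\phi_t$ is dominated by $\omega\setminus\zeta$ when $\omega$ has law $\phi_{t+h}$. With Menger's theorem, the latter gives (S2).
If $|\omega|$ is the number of open edges, then $|\omega|-H$ is increasing, so by the FKG inequality
\[
-\frac{d}{dt}\log\phi_t[H=0]\geq c\big(\phi_t[|\omega|]-\phi_t[|\omega|\mid H=0]\big)\geq c\,\phi_t[H]
\]
in finite volume, which gives (S3). For (S4), each cell is met by boundedly many of the $k$ paths, so there are $ck$ suitable points $z$ with disjoint sets $W_z$.

Note that if the projections of two paths, viewed as polygonal curves, intersect, then the paths come within distance $1$ of each other.
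Let $H(n)$ be the maximal number of edge-disjoint open left-right crossings of $\pi^{-1}([0,4n]\times[0,n])$.

\paragraph{Step 1: One scale.} We prove that for $t_0=\beta_*+\delta$,
\begin{equation}\label{eq:seed}
\liminf_{n\to\infty}\phi_{t_0}[H(n)=0]=0.
\end{equation}
The geometric construction is adapted from Duminil-Copin, Sidoravicius and Tassion \cite{DST}.
Take $h=\delta/2$, and let $\omega$ have law $\phi_{\beta_*+h}$. Given $\varepsilon>0$, choose $k$ large, then $\lambda$ large, and then $l$ with $\phi_{\beta_*}[Q(l)\nleftrightarrow\infty]\leq e^{-4\lambda}$.
By uniqueness of the infinite cluster, there is $l'>l$ such that, with probability at least $1-\varepsilon$, exactly one $\omega$-cluster of $Q(z,l')$ connects $Q(z,l)$ to $\partial Q(z,l')$.
Denote it by $\mathcal K_z$.

For $n>2l'$ and a set of integers $I\subset[-n,n]$, put
\[
f_n(I)=-\log\phi_{\beta_*}\big[Q(l)\nleftrightarrow\pi^{-1}(\{n\}\times I)\text{ in }Q(n)\big].
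\]
By the FKG inequality $f_n$ is subadditive, and with the rotation symmetry we get $f_n([-n,n])\geq\lambda$. By finite energy, $f_n\leq C$ on single points.
Let $a_n$ be minimal and $a'_n$ maximal such that $f_n([-n,a_n])\geq\lambda/4$ and $f_n([a'_n,n])\geq\lambda/4$.
Both values are at most $\lambda/4+C$, so the interval $I_n=(a_n,a'_n)\cap\Z$ satisfies $f_n(I_n)\geq\lambda/4$.

Since $1\leq|I_n|\leq2n$, there are arbitrarily large $n$ with $|I_{3n}|\leq4|I_n|$. Fix one.
Some interval $I\subset I_{3n}$ has $|I|\leq|I_n|$ and $f_{3n}(I)\geq\lambda/16$. Choose $y$ with $I\subset y+I_n$, so that $|y|\leq4n$, and put $v=(2n,y)$.
The right sides of $B(3n)$ and $B(v,n)$ lie on the same line. By (S2), except with probability $3\rho^{-k}e^{-\lambda/16}\leq\varepsilon$, the configuration $\omega$ contains
\begin{itemize}\itemsep0pt
\item a path $\gamma$ in $Q(3n)$ from $Q(l)$ to $\pi^{-1}(\{3n\}\times I)$,
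\item edge-disjoint paths $\gamma^-_1,\ldots,\gamma^-_k$ in $Q(v,n)$ from $Q(v,l)$ to the part of the right side below $I$,
\item edge-disjoint paths $\gamma^+_1,\ldots,\gamma^+_k$ in $Q(v,n)$ from $Q(v,l)$ to the part of the right side above $I$.
\end{itemize}
Suppose also that $\mathcal K_0$ and $\mathcal K_v$ exist. Then $\gamma$ meets $\mathcal K_0$, and each $\gamma_i^\pm$ meets $\mathcal K_v$. If $\gamma$ visits $Q(v,l)$, it meets $\mathcal K_v$ too.
Otherwise, note that the projections of $\gamma_i^-$ and $\gamma_i^+$, joined by a segment in the square $B(v,l)$, separate the two ends of $\pi(\gamma)$ in the half-plane $\{z_1\leq3n\}$.
So for each $i$, one of $\gamma_i^\pm$ comes within distance $1$ of $\gamma$, and (S4) applies to at least $k/2$ paths with the same sign.
Altogether, with probability at least $1-4\varepsilon$, the clusters $\mathcal K_0$ and $\mathcal K_v$ exist and are connected in $Q(6n)$ by $\omega\cup\zeta$.

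By symmetry, the same holds for every edge of the square lattice $\Z v+\Z v^\perp$, whose mesh is between $2n$ and $5n$.
This lattice contains a path which stays within distance $10n$ of the horizontal midline of $[0,400n]\times[0,100n]$ and extends $10n$ beyond both ends,
and whose number of edges is bounded by an absolute constant. By (S1), $\phi_{t_0}[H(100n)=0]\leq C\varepsilon$. This proves \eqref{eq:seed}.

\paragraph{Step 2: Many crossings.} We prove that for infinitely many $n$,
\begin{equation}\label{eq:many}
\phi_{t_0+6\delta}[H(n)]\geq n^{1/3}.
\end{equation}
No independence is available, and we use (S3) in its place; related uses of such inequalities appear in \cite{DM,MR}.

Call the translates of $[0,4n]\times[0,n]$ and $[0,n]\times[0,4n]$ by $n\Z^2$ \emph{bricks}. A horizontal and a vertical brick are \emph{linked} if they share an $n\times n$ square.
Their long crossings then intersect in projection. In each brick that has $k$ edge-disjoint $\omega$-open long crossings, select $k$ of them by a rule depending only on $\omega$ in that brick.
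A linked pair is \emph{glued} if both bricks have selected crossings, and each selected crossing of either brick is joined, as in (S4), to a selected crossing of the other.
Along any sequence of bricks in which consecutive pairs are glued, a crossing of the first brick is connected to a crossing of the last one by $\omega\cup\zeta$, within distance $2$ of the bricks.
Suppose that a brick has no long crossing with probability at most $\eta$ at parameter $t$, and that $\omega$ is sampled at parameter $t+h$. By (S2) and (S4), a linked pair fails to be glued with probability at most
\begin{equation}\label{eq:glue}
2\rho^{-k}\eta+2k\exp(-c\rho^Ck).
\end{equation}

Let $m_0$ be a large integer, and put $m_{j+1}=m_j^2$, $h_j=2^{-j}\delta$, $t_{j+1}=t_j+3h_j$ and $n_{j+1}=m_jn_j$. We show by induction that
\begin{equation}\label{eq:ind}
\phi_{t_j}[H(n_j)=0]\leq\exp(-m_j^{1/3}).
\end{equation}
By \eqref{eq:seed}, we can choose $n_0\geq3$ such that this holds for $j=0$. Assume it for $j$, and use \eqref{eq:glue} with $n=n_j$, $h=h_j$ and $k=\lfloor m_j^{1/4}\rfloor$.
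Since $m_j=m_0^{2^j}$ and $\rho=c2^{-j}\delta$, the bound is at most $1/(16m_j)$ for every $j$, provided that $m_0$ is large.
The strip $[0,4n_{j+1}]\times[0,4n_j]$ is traversed by a sequence of at most $8m_j$ linked bricks, and all its consecutive pairs are glued with probability at least $\frac12$.
The rectangle $[0,4n_{j+1}]\times[0,n_{j+1}]$ contains $\lfloor m_j/6\rfloor$ such strips, separated by $2n_j$ from each other and by at least $n_j$ from its top and bottom. By (S1),
\[
\phi_{t_j+2h_j}[H(n_{j+1})]\geq m_j/20.
\]
By (S3), $\phi_{t_{j+1}}[H(n_{j+1})=0]\leq\exp(-\rho m_j/20)\leq\exp(-m_j^{2/3})$, which is \eqref{eq:ind} for $j+1$.
Since $n_{j+1}=n_0m_j^2/m_0$, the last display also gives \eqref{eq:many}.

\paragraph{Step 3: Free boundary conditions.}
Take a large $n$ satisfying \eqref{eq:many} and put $N=n^4$. By \eqref{eq:int}, there is $t\in[t_0+6\delta,t_0+7\delta]$ at which $\Delta(N-4n)\leq C/N$.
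Changing one edge changes $H(n)$ by at most $1$. So a monotone coupling gives, at parameter $t$,
\[
\phi^0_{Q(N)}[H(n)]\geq n^{1/3}-Cn^2/N.
\]
By (S3), $\phi^0_{Q(N)}[H(n)=0]\leq\exp(-cn^{1/3})$ at parameter $t+\delta$.

Now let $\omega$ have law $\phi^0_{W(R)}$ at parameter $t+2\delta$, and take $h=\delta$ and $k=\lfloor n^{1/4}\rfloor$.
The points $z\in N\Z^2$ with $B(z,4N)\subset R$ form a rectangle $R'$. Call $z\in R'$ \emph{occupied} if all linked pairs of bricks in $B(z,2N)$ are glued, and \emph{vacant} otherwise.
By \eqref{eq:glue} and monotonicity in the boundary condition, given $\omega$ and $\zeta$ outside $Q(z,4N)$, the point $z$ is vacant with probability at most $CN^2\exp(-cn^{1/4})$.
We fix $n$ so large that any $j$ given points are all vacant with probability at most $\varepsilon_0^j$, where $\varepsilon_0$ is a small absolute constant.

Let $z_x,z_y\in R'$ be nearest to $x$ and $y$. If no nearest neighbour path of occupied points joins them, then some $*$-connected set of vacant points meets every path between them in $R'$.
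If this set has $j<w/(4N)$ points, it lies in a $j\times j$ square whose complement in $R'$ is connected, so that square contains $z_x$ or $z_y$. Thus the probability that there is no occupied path is at most
\[
\sum_{j\geq1}\big(2(2j+1)^2+w^6\,\mathbf 1_{j\geq w/(4N)}\big)(C_0\varepsilon_0)^j\leq\frac12
\]
for $w\geq w_0$. Since $t+3\delta\leq\beta$, (S1) shows that at parameter $\beta$ the boxes $Q(z_x,2N)$ and $Q(z_y,2N)$ are connected with $\phi^0_{W(R)}$-probability at least $\frac12$.
By the FKG inequality, at the price of a constant factor we may also require that all edges of $W(R\cap B(z_x,10N))$ and $W(R\cap B(z_y,10N))$ are open. Then $x\leftrightarrow y$.
\end{proof}

\section{An exceptional temperature}

The exceptional set in Theorem~\ref{thm:sym} cannot be reduced to $\{\beta_c\}$, because a further first order transition may take place inside the ordered phase.

\begin{theorem}\label{thm:ex}
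For all large $q$, there are symmetric nearest neighbour couplings on $\Z^2\times\{0,1\}$ such that \eqref{eq:AH} fails at some $\beta>\beta_c$.
\end{theorem}

\begin{proof}
We follow the argument of Koteck\'y and Shlosman \cite{KS}. Give coupling $1$ to the edges of the upper layer and $1/(2\log q)$ to the vertical edges.
Give the lower layer a coupling so large that $\beta_c<1$. Let $\beta\in[1,2\log q]$.
Call an edge of the upper layer ordered if it is monochromatic, and call a unit square of this layer mixed if it has both ordered and non-ordered edges.

On an even torus the model is reflection positive for reflections through sites. The chessboard estimate \cite[Theorem~5.8]{Bis} bounds the probability that distinct squares carry prescribed patterns
by a product over these squares. Each factor is the probability that the pattern, extended by reflections, covers the whole torus, raised to the inverse of the number of squares in the torus.
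Suppose that the extended pattern has asymptotically $g$ ordered edges and $\kappa$ ordered clusters per site.
The vertical edges contribute a weight between $1$ and $e$ per site, and the partition function of the upper layer alone is at least $\max(e^{2\beta},q)$ per site.
So the factor is asymptotically at most
\[
e\cdot e^{\beta g}q^{\kappa}/\max(e^{2\beta},q).
\]
For a mixed square, $(g,\kappa)$ is $(\frac12,\frac12)$, $(1,0)$ or $(1,\frac14)$, and the factor is at most $e\,q^{-1/4}$.
Hence, in any Gibbs state obtained as a limit of torus measures, $j$ given squares are all mixed with probability at most $(16e\,q^{-1/4})^j$.
Two non-mixed squares with a common side have the same type. By the Peierls argument, if $q$ is large, then for any two edges of the upper layer
the probability that the first is ordered and the second is not is at most $\frac1{10}$.

Suppose that \eqref{eq:AH} holds for all $\beta\in[1,2\log q]$. Then at each $\beta$ the set of ordered edges has the same law in all Gibbs states, and this law is translation invariant and tail trivial.
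Let $p(\beta)$ be the probability that a horizontal edge is ordered. It is continuous in $\beta$, since weak limits of Gibbs states are Gibbs states.
Taking two distant edges, we get $p(1-p)\leq\frac1{10}$, so $p\neq\frac12$.
However, $p(1)\leq e^5/q$, by conditioning on all colours but one. At $\beta=2\log q$ a square without ordered edges has $(g,\kappa)=(0,1)$ and probability at most $e\,q^{-3}$, so $p(2\log q)>\frac12$.
This is a contradiction.
\end{proof}

\begin{remark}
\begin{enumerate}\itemsep0pt
\item[(1)]
The two layers in this example are not equivalent. We do not know whether exceptional values $\beta>\beta_c$ exist for a translation invariant finite range interaction on $\Z^2$ itself,
nor whether Gibbs states at exceptional values are always translation invariant.
\item[(2)]
Without symmetry, Theorem~\ref{thm:main} and \eqref{eq:int} give \eqref{eq:AH} at almost every $\beta$ at which (A1) holds.
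To prove (A1) for all $\beta>\beta_c$ in that case, one would need a substitute for \eqref{eq:seed} in two independent directions.
\item[(3)]
For the nearest neighbour model, \cite{CV,CDIV} also give a finite volume version of \eqref{eq:AH} with error $n^{-1/2+o(1)}$.
The proof above does not give this rate, since it translates the interface along one square at a time.
\end{enumerate}
\end{remark}

\end{document}
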